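\documentclass[reqno]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}

\title[Bounds for almost all Hurwitz zeta functions]{Beyond the Korobov--Vinogradov exponents\\ for almost all Hurwitz zeta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hurwitz zeta function, exponential sums, Korobov--Vinogradov method, tangencies, entropy}
\subjclass[2020]{Primary 11M35, 11L07; Secondary 11K99, 28A78.}

\begin{document}

\begin{abstract}
We prove that, for almost every $u\in(0,1]$, the Hurwitz zeta function satisfies
$|\zeta(\sigma+it,u)-u^{-\sigma-it}|\le A|t|^{B(1-\sigma)^3}\log^{1/3}|t|$
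for $1/2\le\sigma\le1$ and all sufficiently large $|t|$, where $A$ and $B$ are absolute constants. The Korobov--Vinogradov method gives the exponents $3/2$ and $2/3$ in place of $3$ and $1/3$. The underlying estimate saves $N^{c/\sqrt\lambda}$, instead of $N^{c/\lambda^2}$, in sums of length $N=t^{1/\lambda}$, and for large $\lambda$ it allows arbitrary bounded coefficients. Its proof rests on a new bound for tangencies between plane curves.
\end{abstract}
\maketitle

\section{Introduction}
Let $\zeta(s,u)$ be the Hurwitz zeta function, the continuation of $\sum_{n\ge0}(n+u)^{-s}$, where $s=\sigma+it$ and $0<u\le1$. Near the line $\sigma=1$, the method of Korobov \cite{Kor} and Vinogradov \cite{Vin} leads to the estimate
\begin{equation}\label{richert}
|\zeta(s,u)-u^{-s}|\le A|t|^{B(1-\sigma)^{3/2}}\log^{2/3}|t|,\qquad |t|\ge3,\quad \tfrac12\le\sigma\le1.
\end{equation}
Richert \cite{Ric} obtained a bound of this shape with $B=100$. Ford \cite{For} proved \eqref{richert} for every $u$ with $A=76.2$ and $B=4.45$, and Bellotti \cite{Bel} lowered these values to $A=70.6995$ and $B=4.43795$. If a factor $|t|^\varepsilon$ is allowed, Heath-Brown's derivative test \cite{HB} gives $B<1/2$. All these works concern the constants. The exponents $3/2$ and $2/3$ come from the method of 1958.

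For rational $u$ the situation has recently changed. The zero-free half-plane $\sigma>7/8$ for Dirichlet $L$-functions announced in \cite{OAI} implies that $\zeta(s,u)\ll_{u,\sigma,\varepsilon}|t|^\varepsilon$ in that half-plane. This deduction uses Euler products and gives nothing for irrational $u$. We know of no published improvement of either exponent in \eqref{richert} for a set of shifts of positive measure.\footnote{The preprint \cite{Nak} claims a polylogarithmic bound on the critical line for almost every $u$. To our knowledge this claim has not been confirmed.}

Our main result improves both exponents for almost every shift.

\begin{theorem}\label{thmzeta}
There are absolute constants $A,B,c>0$ with the following property. For every $T\ge3$ and every $u\in(0,1]$ outside a set of measure at most $A\exp(-c\log^{2/3}T)$, we have
\begin{equation}\label{main}
|\zeta(s,u)-u^{-s}|\le A|t|^{B(1-\sigma)^{3}}\log^{1/3}|t|\qquad\text{for all } |t|\ge T,\quad \tfrac12\le\sigma\le1.
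\end{equation}
In particular, for almost every $u$, \eqref{main} holds for all $|t|\ge t_0(u)$.
\end{theorem}

No values of $t$ are excluded once $|t|\ge t_0(u)$. On the other hand, the theorem is a metric statement: it does not improve \eqref{richert} for any prescribed $u$. We have not computed the constants.

Like \eqref{richert}, Theorem \ref{thmzeta} comes from a bound for short sums. For complex numbers $a_n$ with $|a_n|\le1$, put
\[
S(N,t,u)=\max_{N<R\le2N}\Big|\sum_{N<n\le R}a_n(n+u)^{-it}\Big|.
\]
When $a_n=1$ and $t=N^\lambda$, Vinogradov's mean value theorem gives $S(N,t,u)\ll N^{1-c/\lambda^2}$. We proceed differently. A power of the sum is an average of $e^{-itF(u)}$ over the functions $F(u)=\sum_i\log(n_i+u)$, and we regard these functions as curves in the plane. If the average is large for many $u$, with $t$ allowed to depend on $u$, then the curves must be tangent to each other very often. The next theorem limits how often this can happen.

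We write $\|P\|_b=\max_{|x|\le b}|P(x)|$, with $x$ complex, and we count zeros with multiplicity.

\begin{theorem}\label{thmtang}
For every $\beta\ge1$ there are $K,C,c>0$ with the following property. Let $J\ge1$ be an integer, let $a\ge CJ^3$, and put $\delta=2^{-a}$ and $G=\lfloor a/K\rfloor$. Let $\cP$ be a set of at most $\delta^{-\beta}$ real polynomials of degree at most $a/20$. Suppose that, for distinct $P,Q\in\cP$, the difference $P-Q$ has at most $J$ zeros in $|x|\le2$ and $\|P-Q\|_1\ge\delta^{1/10}$.

Consider the $2^G\#\cP$ pairs $(P,I)$, where $P\in\cP$ and $I\subset[0,1)$ is a dyadic interval of length $2^{-G}$. The proportion of these pairs for which
\[
\sup_{I}|P-Q|\le\delta\quad\text{for some }Q\in\cP\setminus\{P\}
\]
is at most $\delta^{c/J}$.
\end{theorem}

The closest earlier result is due to Zahl \cite{Zah}; see \cite{ESZ} for exact tangencies. Using polynomial partitioning, Zahl bounds the number of suitably broad tangency rectangles of size $\delta\times\delta^{1/K}$ by $\delta^{-\varepsilon}(\#\cP)^{1+1/K}$. This beats the trivial bound only when $\#\cP<\delta^{-1}$. We need much larger families, and we need $J$ to grow with $1/\delta$. Our proof uses the entropy of a random walk that passes from one curve to another at points of tangency.

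Theorem \ref{thmtang} lets us pass to short intervals on which the curves are polynomials of bounded degree and are still well separated. There the restricted projection theorem of Gan, Guo and Wang \cite{GGW} applies, and we obtain a maximal inequality.

\begin{theorem}\label{thmmax}
There are absolute constants $C,c>0$ with the following property. Let $J\ge1$ be an integer and let $\log T\ge CJ^3$. Let $\cP$ be a set of at most $T^2$ real polynomials $P$ of degree at most $(\log T)/2000$ with $\|P\|_2\le1$. Suppose that, for distinct $P,Q\in\cP$, the difference $P-Q$ has at most $J$ zeros in $|x|\le2$ and $\|P-Q\|_1\ge T^{-1/1000}$. Then, whenever $|c_P|\le1$,
\[
\int_0^1\sup_{T\le t\le2T}\Big|\sum_{P\in\cP}c_Pe^{-itP(u)}\Big|\,du\le CT^{2-c/J}.
\]
\end{theorem}

In our application one can take $J$ of order $\sqrt\lambda$. This gives the following estimate.

\begin{theorem}\label{thmsum}
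There are absolute constants $C,c,\lambda_0>0$ with the following property. Let $N\ge2$ be an integer, let $T=N^\lambda$ with $\lambda\ge\lambda_0$, and let $|a_n|\le1$. For every $u\in(0,1]$ outside a set of measure at most $C\exp(-c\log^{2/3}T)$, we have
\[
S(N,t,u)\le CN^{1-c/\sqrt\lambda}\qquad\text{for all }T\le t\le2T.
\]
\end{theorem}

This bound is non-trivial once $\log N$ exceeds a large multiple of $\log^{1/3}T$, whereas Vinogradov's bound requires $\log^{2/3}T$. The exceptional set may depend on the coefficients, which are otherwise arbitrary. For instance, they may be values of a character or of the M\"obius function.

\section{Background}
We first collect the results that we will quote. The first two lemmas are used only in the ranges where Theorem \ref{thmsum} is not needed, and to truncate the series for $\zeta(s,u)$.

\begin{lemma}[\cite{Bel} Thm. 1.5, in a weaker form]\label{lemvk}
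Let $a_n=1$, let $N$ be an integer with $2\le N\le t$, and let $\lambda=\log t/\log N$. Then $S(N,t,u)\le10N^{1-1/(133\lambda^2)}$ for $0<u\le1$.
\end{lemma}

\begin{lemma}[\cite{For} Lemmas 7.1 and 7.2]\label{lemford}
Let $\frac12\le\sigma\le1$, $t\ge3$ and $0<u\le1$. If $\sigma\le\frac{15}{16}$ or $t\le10^{100}$, then
\[
|\zeta(s,u)-u^{-s}|\le58.1\,t^{4(1-\sigma)^{3/2}}\log^{2/3}t.
\]
Otherwise $|\zeta(s,u)-\sum_{0\le n\le t}(n+u)^{-s}|\le10^{-80}$.
\end{lemma}

Next, fix $n\ge3$ and let $\gamma(\theta)=(\theta,\theta^2/2!,\dots,\theta^n/n!)$. For small $\delta>0$ and $\theta\in\delta\mathbb Z\cap[-1,1]$, let $\mathbb T_\theta$ be a tiling of $\R^n$ by boxes of size $\delta\times\delta\times1\times\dots\times1$ whose two short sides are parallel to the plane spanned by $\gamma'(\theta)$ and $\gamma''(\theta)$.

\begin{lemma}[\cite{GGW} Thm. 2.1, with $m=2$]\label{lemggw}
Let $0<\alpha<2$ and $\varepsilon>0$. Let $\mu$ be a Borel measure on the unit ball of $\R^n$ that gives mass at most $Mb^\alpha$ to every ball of radius $b$, for all $b>0$. Let $\mathbb W\subset\bigcup_\theta\mathbb T_\theta$, and suppose that every point of the support of $\mu$ lies in at least $\delta^{\varepsilon-1}$ boxes of $\mathbb W$. Then
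\[
\#\mathbb W\gg_{n,\alpha,\varepsilon}\mu(\R^n)M^{-1}\delta^{-1-\alpha+10^{10n}\sqrt\varepsilon}.
\]
\end{lemma}

We will apply Lemma \ref{lemggw} with $n$ an absolute constant. Finally, we need two standard facts.

\begin{lemma}\label{lemmahler}
If $p(y)=c\prod_\rho(y-\rho)$ has degree at most $d$, then
\[
|c|\prod_\rho\max(1,|\rho|)\le6^d\max_{0\le y\le1}|p(y)|.
\]
\end{lemma}
\begin{proof}
By Jensen's formula the left side is at most $\|p\|_1$. In the unit disc $|y|+|y-1|\le3$, so this disc lies in the Bernstein ellipse of $[0,1]$ with parameter $3+2\sqrt2<6$. Now apply Bernstein's bound for a polynomial on that ellipse.
\end{proof}

\begin{lemma}[Large sieve]\label{lemsieve}
Let $T\ge1$ and let $y_1,\dots,y_L\in[-M,M]^2$. Suppose that each square of the grid $T^{-1}\mathbb Z^2$ contains $y_h$ for at most $Y$ indices $h$. Let $\Phi(\xi)=\sum_hc_he^{-i\xi\cdot y_h}$ with $|c_h|\le1$. Then, for every $1$-separated set $\Xi\subset[-2T,2T]^2$,
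\[
\sum_{\xi\in\Xi}|\Phi(\xi)|^2\ll_MT^2YL.
\]
\end{lemma}
\begin{proof}
By Sobolev's inequality on discs of radius $1/2$, it suffices to bound the integral of $|\partial^\alpha\Phi|^2$ over $[-3T,3T]^2$ for $|\alpha|\le2$. Each $\partial^\alpha\Phi$ is a sum of the same form with coefficients $O_M(1)$. Majorize the indicator of the square by $\psi(\xi/T)$, where $\psi\ge0$ is a Schwartz function with compactly supported Fourier transform, and expand. Only the $O(YL)$ pairs with $|y_h-y_{h'}|\ll1/T$ contribute, and each contributes $O_M(T^2)$.
\end{proof}

\section{Proof of Theorem \ref{thmtang}}
In this section logarithms and entropies are taken to base $2$. Let $d\le a/20$ be the largest degree in $\cP$, and put
\[
r=\lceil320(\beta+2)\rceil,\qquad K=40r,\qquad \eta=\Big\lfloor\frac{a}{520J^2}\Big\rfloor.
\]
We take $C$ large in terms of $r$. Since $a\ge CJ^3$, we then have $\eta\ge a^{1/3}$, and $\eta/J$ is as large as we please. In particular, every factor of the form $(a2^J)^{O_r(1)}$ that occurs below is at most $2^\eta$.

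Let $m$ be the proportion to be estimated. We may assume that $m>0$.

\subsection{Tangencies of a fixed shape}
For each interval $I$, choose a maximal collection of disjoint pairs $\{P,Q\}\subset\cP$ with $\sup_I|P-Q|\le2\delta$. If an unpaired polynomial is within $\delta$ on $I$ of another polynomial, then the latter is paired, by maximality. Two unpaired polynomials cannot be within $\delta$ of the same one, again by maximality. Hence the number of paired polynomials is at least half the number of those which are within $\delta$ of another.

We identify $I$ with its left endpoint $z$. Let $\Omega_0$ be the set of $\omega=(P,z)$ such that $P$ is paired on $I$, so that $\#\Omega_0\ge\frac m2\,2^G\#\cP$. If $Q$ is the partner of $P$, write $\iota(\omega)=(Q,z)$ and
\[
D_\omega(x)=Q(x)-P(x)=c_\omega\prod_\rho(x-\rho).
\]
Then $\iota$ is an involution of $\Omega_0$. For $0\le g\le G$ define $\varphi_\omega(g)$ by
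\[
2^{-\varphi_\omega(g)}=|c_\omega|\prod_\rho\max\big(|z-\rho|,2^{-g}\big).
\]
For $|x|\le1$ we have $|x-\rho|\le3\max(|z-\rho|,1)$, and so $\delta^{1/10}\le3^d2^{-\varphi_\omega(0)}$. Lemma \ref{lemmahler}, applied to $D_\omega(z+2^{-G}y)$, gives $2^{-\varphi_\omega(G)}\le2\cdot6^d\delta$. Therefore
\begin{equation}\label{ends}
\varphi_\omega(0)\le a/5,\qquad\varphi_\omega(G)\ge4a/5.
\end{equation}

At most $J$ zeros satisfy $|z-\rho|<1$. List the numbers $\min(G,-\log|z-\rho|)$ for these zeros, padded with zeros, as $\gamma_1\le\dots\le\gamma_J$. Then
\[
\varphi_\omega(g)=\varphi_\omega(0)+\sum_{\nu=1}^J\min(g,\gamma_\nu).
\]
By \eqref{ends}, $\sum_\nu\gamma_\nu\ge3a/5$ and $-JG\le\varphi_\omega(0)\le a/5$. Thus the vector of integer parts of $\varphi_\omega(0),\gamma_1,\dots,\gamma_J$ takes at most $a^{3J}$ values. It is unchanged by $\iota$. Let $(\varphi_0,h_1,\dots,h_J)$ be its most frequent value, and let $\Omega\subset\Omega_0$ be the set on which this value is taken. Then $\iota(\Omega)=\Omega$ and
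\begin{equation}\label{kappa}
\#\Omega=2^{G-\kappa}\#\cP,\qquad\text{where}\quad 0\le\kappa\le\log(2/m)+3J\log a.
\end{equation}
Put
\[
\varphi(g)=\varphi_0+\sum_\nu\min(g,h_\nu),\qquad k(g)=\#\{\nu:h_\nu>g\}.
\]
For $\omega\in\Omega$ we have $0\le\varphi_\omega-\varphi\le J+1$. The function $k$ is non-increasing, and $k(g)=\varphi(g+1)-\varphi(g)$ for integers $0\le g<G$. Also
\begin{equation}\label{sumk}
\sum_{0\le g<G}k(g)=\sum_\nu h_\nu\ge a/2.
\end{equation}

\subsection{Choice of scales}
Call an integer $g\in[0,G)$ \emph{regular} if $k(g)\ge4r$ and $|g-h|\ge13\eta$ for every $h\in\{0,h_1,\dots,h_J\}$. The other integers contribute at most $4rG+26\eta J(J+1)\le a/5$ to \eqref{sumk}. So the regular ones contribute at least $a/4$.

Let $g_1$ be the least regular integer. Given $g_j$, put
\[
k_j=k(g_j),\qquad\Delta_j=\lceil\eta/k_j\rceil,
\]
and let $g_{j+1}$ be the least regular integer that is at least $g_j+20\Delta_j$, if there is one. This produces $g_1<\dots<g_R$, with
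\begin{equation}\label{Delta}
\eta\le k_j\Delta_j\le2\eta,\qquad\frac\eta J\le\Delta_j\le\frac{\eta}{2r},\qquad13\eta\le g_j\le G-13\eta.
\end{equation}
The intervals $[g_j,g_j+20\Delta_j)$ cover the regular integers, and each contributes at most $20\Delta_jk_j\le40\eta$ to \eqref{sumk}. Hence
\begin{equation}\label{rounds}
R\ge\frac a{160\eta}.
\end{equation}
Moreover, $k(g)=k_j$ on $[g_j,g_j+20\Delta_j)$, and $k(g)\ge4r$ for $g\le g_R$. It follows that
\begin{equation}\label{gap}
\varphi(g_{j'})-\varphi(g_j)-2r(g_{j'}-g_j)\ge20\Delta_j(k_j-2r)\ge10\eta\qquad(j'>j).
\end{equation}

\subsection{The random walk}
Let $z^{(g)}$ denote the dyadic interval of length $2^{-g}$ that contains $z$. We use two moves on $\Omega$.
\begin{itemize}
\item A \emph{switch} replaces $\omega$ by $\iota(\omega)$. It adds $D_\omega$ to the current polynomial.
\item A \emph{slide at level $g$} replaces $(P,z)$ by a uniformly chosen $(P,z')\in\Omega$ with $z'\in z^{(g)}$.
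\end{itemize}
Both moves preserve the uniform distribution on $\Omega$.

We start from a uniformly chosen element of $\Omega$ and perform rounds $1,\dots,R$. Round $j$ consists of $r+1$ slides at level $g_j$, with a switch after each of the first $r$. Let $P_j$ be the polynomial at the start of round $j$. Let $z_{j,i}$ be the point after the $i$th slide of this round, and let $D_{j,i}$ be the polynomial added by its $i$th switch. If $(P^*,z^*)$ is the final state of the walk, then
\begin{equation}\label{telescope}
P^*-P_j=\sum_{j'\ge j}\sum_{i=1}^rD_{j',i}.
\end{equation}
We also have $|z^*-z_{j,i}|\le2^{-g_j}$ and $|z^*-z_{j,r+1}|\le2^{-g_j-20\Delta_j}$.

We say that round $j$ is \emph{separated} if the points $z_{j,1},\dots,z_{j,r+1}$ are at mutual distances at least $2^{1-g_j-\Delta_j}$. In that case
\begin{equation}\label{annulus}
2^{-g_j-\Delta_j}\le|z^*-z_{j,i}|\le2^{-g_j}\qquad(1\le i\le r).
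\end{equation}
The key point is that the final state remembers where the switches of a separated round took place. The last step of the proof is Prony's classical method for recovering nodes from moments.

\begin{lemma}\label{lemdecode}
Suppose that two outcomes of the walk have the same $P_j$ and the same $(P^*,z^*)$, and that round $j$ is separated in both. Mark the second outcome by primes. Then each of $z_{j,1},\dots,z_{j,r}$ is within $2^{-g_j-\eta}$ of one of $z'_{j,1},\dots,z'_{j,r}$.
\end{lemma}
\begin{proof}
We drop the index $j$ from $g_j,k_j,\Delta_j,z_{j,i}$ and $D_{j,i}$. For $1\le i\le r$ put
\[
w_i=\frac{2^{-g}}{z^*-z_i},\qquad\alpha_i=2^{\varphi(g)}D_i(z^*).
\]
By \eqref{annulus}, $1\le|w_i|\le2^\Delta$.

Since $g$ is regular, exactly $k$ zeros of $D_i$ satisfy $|\rho-z_i|\le2^{-g-13\eta}$, and all the others satisfy $|\rho-z_i|\ge2^{-g+13\eta-1}$. We call these zeros near and far, respectively. For a near zero, $2^g|z^*-\rho|$ lies between $2^{-\Delta-1}$ and $2$. The product of $|z^*-\rho|/|z_i-\rho|$ over the far zeros lies between $1/2$ and $2$. From the definition of $\varphi_\omega$ and \eqref{Delta} we get
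\begin{equation}\label{amplitude}
2^{-3\eta}\le2^{-k(\Delta+1)-J-2}\le|\alpha_i|\le2^{k+1}\le2^\eta.
\end{equation}

Now write
\[
2^{\varphi(g)}D_i(z^*+2^{-g}y)=\alpha_i\prod_\rho(1+w_\rho y),\qquad w_\rho=\frac{2^{-g}}{z^*-\rho}.
\]
Up to an error of at most $2^{2\Delta+2-13\eta}$, the number $w_\rho$ equals $w_i$ for a near zero and $0$ for a far zero. Let $0\le l<2r$. The coefficient of $y^l$ in the product then differs from $\binom klw_i^l$ by at most
\[
l\,d^l\,2^{(l-1)(\Delta+1)}\,2^{2\Delta+2-13\eta}\le2^{-11\eta},
\]
because $2r\Delta\le\eta$.

Next consider a polynomial $D=D_{j',i}$ from a later round, and put $g'=g_{j'}$ and $z=z_{j',i}$. If $|x-z^*|\le2^{-g'}$, then $|x-z|\le2^{1-g'}$. We use $|x-\rho|\le3\max(|z-\rho|,2^{-g'})$ for the at most $J$ zeros with $|z-\rho|<1$, and $|x-\rho|\le(1+2^{1-g'})|z-\rho|$ for the others. This gives $|D(x)|\le3^{J+1}2^{-\varphi(g')}$. By Cauchy's inequality and \eqref{gap}, the coefficient of $y^l$ in $2^{\varphi(g)}D(z^*+2^{-g}y)$ has modulus at most
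\[
3^{J+1}2^{\varphi(g)-\varphi(g')+l(g'-g)}\le3^{J+1}2^{-10\eta}.
\]
There are at most $ra$ such polynomials $D$.

Let $\binom klb_l$ be the coefficient of $y^l$ in $2^{\varphi(g)}(P^*-P_j)(z^*+2^{-g}y)$. By \eqref{telescope} and the estimates above,
\[
\Big|b_l-\sum_{i=1}^r\alpha_iw_i^l\Big|\le2^{-9\eta}\qquad(0\le l<2r).
\]
The numbers $b_l$ are the same for both outcomes. Hence
\begin{equation}\label{moments}
\Big|\sum_{i=1}^r\alpha_iw_i^l-\sum_{i=1}^r\alpha_i'(w_i')^l\Big|\le2^{1-9\eta}\qquad(0\le l<2r).
\end{equation}

Fix $i$, and let $q(X)=\prod_{h\ne i}(X-w_h)\prod_h(X-w_h')$, where $h$ runs from $1$ to $r$. This polynomial has degree $2r-1$, and the moduli of its coefficients sum to at most $2^{2r(\Delta+1)}\le2^{2\eta}$. So \eqref{moments} gives $|\alpha_iq(w_i)|\le2^{1-7\eta}$, and \eqref{amplitude} gives $|q(w_i)|\le2^{1-4\eta}$.

Within distance $2^{-g}$ of $z^*$, the map $z\mapsto2^{-g}/(z^*-z)$ multiplies distances by at least $2^g$. Both rounds are separated, so every factor of $q(w_i)$ has modulus at least $2^{-\Delta}$, except possibly the one that comes from the point $z_h'$ nearest to $z_i$. Therefore
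\[
2^g\min_h|z_i-z_h'|\le2^{1-4\eta+2r\Delta}\le2^{-\eta}.\qedhere
\]
\end{proof}

\subsection{The entropy count}
For $(P,z)$ uniform in $\Omega$ and integers $0\le g\le G$, put $\kappa(g)=g-H(z^{(g)}\mid P)$. Then
\begin{equation}\label{entropy}
H\big(z^{(g')}\mid P,z^{(g)}\big)=g'-g-\kappa(g')+\kappa(g)\qquad(g\le g'\le G).
\end{equation}
The left side is at most $g'-g$, so $\kappa(g)$ is non-decreasing. We have $\kappa(0)=0$ and, by \eqref{kappa}, $\kappa(G)=G-\log\#\Omega+H(P)\le\kappa$.

The state of the walk is uniformly distributed at all times. So \eqref{entropy} is also the entropy of $z^{(g')}$ just after a slide at level $g$, conditional on the whole history before that slide.

We first show that most rounds are separated. Fix $j$ and $i<i'$, and let $p$ be the probability that $|z_{j,i}-z_{j,i'}|<2^{1-g_j-\Delta_j}$. Given the history before the slide that produces $z_{j,i'}$, this event leaves at most five possibilities for $z_{j,i'}^{(g_j+\Delta_j)}$. Hence
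\[
\Delta_j-\kappa(g_j+\Delta_j)+\kappa(g_j)\le1+\log5+(1-p)\Delta_j,
\]
and so $p\Delta_j\le4+\kappa(g_j+\Delta_j)-\kappa(g_j)$. Let $p_j$ be the probability that round $j$ is not separated. There are at most $r^2$ pairs $i<i'$, the intervals $[g_j,g_j+\Delta_j]$ are disjoint, and $\Delta_j\ge\eta/J$. Thus
\begin{equation}\label{failure}
\sum_jp_j\le\frac{r^2J}\eta(4R+\kappa).
\end{equation}

Let $\cH_j$ be the history before round $j$, and let $\cH_{R+1}$ be the whole walk. Put $Y_j=(z_{j,i}^{(g_j+\eta)})_{1\le i\le r}$ and $Z=(P^*,z^*)$. By the chain rule and \eqref{entropy},
\begin{equation}\label{lowerY}
H(Y_j\mid\cH_j)\ge r\big(\eta-\kappa(g_j+\eta)+\kappa(g_j)\big).
\end{equation}
Given $\cH_j$, the vector $Y_j$ takes at most $2^{r\eta}$ values. If we are also given $Z$, and round $j$ is separated, then Lemma \ref{lemdecode} leaves at most $(3r)^r$ values. Therefore
\begin{equation}\label{upperY}
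H(Y_j\mid\cH_j,Z)\le1+r\log(3r)+p_jr\eta.
\end{equation}
Since $\cH_{j+1}$ determines $\cH_j$ and $Y_j$, we have
\[
H(Z\mid\cH_j)-H(Z\mid\cH_{j+1})\ge H(Y_j\mid\cH_j)-H(Y_j\mid\cH_j,Z).
\]

We sum this over $j$. The left side sums to at most $\log\#\Omega\le(\beta+1)a$. Consecutive $g_j$ differ by at least $20\eta/J$, so no point lies in more than $J$ of the intervals $[g_j,g_j+\eta)$. Hence $\sum_j(\kappa(g_j+\eta)-\kappa(g_j))\le J\kappa$. From \eqref{failure}, \eqref{lowerY}, \eqref{upperY} and \eqref{rounds} we obtain
\begin{align*}
(\beta+1)a&\ge R\big(r\eta-1-r\log(3r)-4r^3J\big)-2r^3J\kappa\\
&\ge\tfrac12rR\eta-2r^3J\kappa\ \ge\ (\beta+2)a-2r^3J\kappa.
\end{align*}
So $\kappa\ge a/(2r^3J)$. Since $J^2\le a^{2/3}$ and $a$ is large, \eqref{kappa} now gives $\log(1/m)\ge a/(4r^3J)$. This proves Theorem \ref{thmtang} with $c=1/(4r^3)$.

\begin{remark}
Bounding the size of a graph from below through the entropy of a stationary walk is a familiar idea; compare \cite{AHL}. Here it is applied at many nested scales, and the information gained at the different scales adds up.
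\end{remark}

\section{Proof of Theorem \ref{thmmax}}
We treat polynomials of bounded degree first, and then reduce the general case to this one.

\subsection{Case of bounded degree}
The next lemma is a Fourier-analytic consequence of Lemma \ref{lemggw}. For related work on the size of restricted projections, see \cite{JO}.

\begin{lemma}\label{lembounded}
For every $n\ge3$ there is $\varepsilon>0$ with the following property. Let $T\ge1$, and let $V$ be a set of at most $T^2$ polynomials of degree less than $n$ with coefficients in $[-1,1]$. Suppose that $\max_{[0,1]}|v-w|\ge\frac12T^{-1/100}$ for distinct $v,w\in V$. Then, whenever $|c_v|\le1$,
\[
\int_0^1\sup_{T\le t\le2T}\Big|\sum_{v\in V}c_ve^{-itv(x)}\Big|\,dx\ll_nT^{2-\varepsilon}.
\]
\end{lemma}
\begin{proof}
Implied constants may depend on $n$, and we may assume that $T$ is large. Define $\varepsilon$ by $10^{10n}\sqrt\varepsilon=0.03$, and let $\Theta=T^{-1}\mathbb Z\cap[0,1]$.

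For $\theta\in\Theta$, call a square of the grid $T^{-1}\mathbb Z^2$ \emph{heavy} if it contains $(v(\theta),v'(\theta))$ for more than $T^{1/5}$ elements $v\in V$. For each $\theta$ there are at most $T^{9/5}$ heavy squares. Call the pair $(v,\theta)$ heavy if $(v(\theta),v'(\theta))$ lies in one of them. We claim that
\begin{equation}\label{heavy}
\#\{(v,\theta)\text{ heavy}\}\ll T^{3-\varepsilon}.
\end{equation}

Identify $v$ with the vector $\mathbf v=c_n(v(0),v'(0),\dots,v^{(n-1)}(0))$, where $c_n>0$ is so small that $|\mathbf v|\le1/2$. Then $\mathbf v\cdot\gamma'(\theta)=c_nv(\theta)$ and $\mathbf v\cdot\gamma''(\theta)=c_nv'(\theta)$. Let $V'$ be the set of $v$ that belong to at least $T^{1-\varepsilon}$ heavy pairs. Let $\mu$ be the measure that spreads mass $T^{-2}$ uniformly over each ball $B(\mathbf v,1/T)$ with $v\in V'$.

The centres of these balls are at mutual distances $\gg T^{-1/100}$. A ball of radius $b$ that meets only one of them has mass at most $T^{-2}\min(1,(bT)^n)\le b^2$, and the total mass is at most $1$. So every ball of radius $b$ has mass $\ll T^{0.02}b^{1.9}$.

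Take $\delta=1/T$ in Lemma \ref{lemggw}. Let $\mathbb W$ consist of the boxes of $\mathbb T_\theta$ that meet $B(\mathbf v,1/T)$, for all heavy pairs $(v,\theta)$. Each heavy square accounts for $O(1)$ boxes, so $\#\mathbb W\ll T^{2.8}$. The lemma gives
\[
T^{2.8}\gg\mu(\R^n)\,T^{-0.02}\,T^{2.9-0.03}.
\]
Hence $\#V'\ll T^{2-1/20}$, and \eqref{heavy} follows.

Now divide $[0,1]$ into $\lceil T^{3/5}\rceil$ equal intervals $I$. In each of them choose the point $\theta_I\in\Theta\cap I$ that belongs to the fewest heavy pairs. For $x\in I$, we remove from the sum those $v$ for which $(v,\theta_I)$ is heavy. By \eqref{heavy}, this changes the integral by $O(T^{2-\varepsilon})$.

Fix $I$ and write $\theta=\theta_I$. For $x\in I$ and $t\le2T$,
\[
tv(x)=tv(\theta)+t(x-\theta)v'(\theta)+O(T^{-1/5}).
\]
So the remaining sum is $\Phi(t,t(x-\theta))+O(T^{2-1/5})$, where
\[
\Phi(\xi_1,\xi_2)=\sum_{(v,\theta)\text{ not heavy}}c_ve^{-i(\xi_1v(\theta)+\xi_2v'(\theta))}.
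\]
Let $X$ be the set of $x\in I$ for which $|\Phi(t,t(x-\theta))|>T^{2-1/20}$ for some $t=t(x)\in[T,2T]$. Points of $X$ at distance at least $2/T$ give frequencies $(t,t(x-\theta))$ at distance at least $1$. By Lemma \ref{lemsieve}, a $(2/T)$-separated subset of $X$ therefore has
\[
\ll T^{21/5}\,T^{-4+1/10}=T^{3/10}
\]
elements. Thus $X$ has measure $\ll T^{-7/10}\ll T^{-1/10}|I|$. We use the trivial bound $T^2$ on $X$ and sum over $I$. The lemma follows.
\end{proof}

\subsection{General case}
We apply Theorem \ref{thmtang} with $\delta=T^{-1/100}$ and $\beta=200$. Its hypotheses hold, and $K$ is now an absolute constant. Since $T$ is large, $2^{-G}\le T^{-1/(200K)}$. Put $n=\lceil400K\rceil$, so that $2^{-Gn}\le T^{-2}$.

On each dyadic interval $I=[z,z+2^{-G})$, remove from the sum every $P$ that is within $\delta$ on $I$ of another element of $\cP$. By Theorem \ref{thmtang}, this changes the integral by at most $\delta^{c/J}T^2$.

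For each remaining $P$, let $v_P(x)$ be the Taylor polynomial of degree less than $n$ of $P(z+2^{-G}x)$ at $x=0$. Since $\|P\|_2\le1$, Cauchy's inequality shows that the coefficients of $v_P$ lie in $[-1,1]$, and that
\[
|P(z+2^{-G}x)-v_P(x)|\le2T^{-2}\qquad(0\le x\le1).
\]
In particular, the polynomials $v_P$ are at mutual distances at least $\delta/2$ on $[0,1]$. By Lemma \ref{lembounded}, what remains of the integral over $I$ is $\ll|I|T^{2-\varepsilon}$, where $\varepsilon$ and the implied constant are absolute. Summing over $I$ completes the proof of Theorem \ref{thmmax}.

\section{Proof of Theorem \ref{thmsum}}
The interval $(N,2N]$ is covered by two intervals $(2^\nu,2^{\nu+1}]$ with $\nu\ge1$, and passing to these changes $\lambda$ by a factor of at most $2$. Since the coefficients are arbitrary, we may assume that $N$ is a power of $2$.

Put $k=\lceil10\sqrt\lambda\rceil$, so that $100\lambda\le k^2\le121\lambda$. We may also assume that
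\begin{equation}\label{range}
\log N\ge C_0k
\end{equation}
for a large absolute constant $C_0$. Otherwise $N^{1/\sqrt\lambda}\ll1$, and the theorem is trivial.

\subsection{Construction of the curves}
Let $M$ be the largest power of $2$ with $M^k\le N^{1/2}$. By \eqref{range}, $M^k\ge N^{1/4}$. A \emph{chain} is a sequence of real intervals
\[
(N,2N]=W_0\supset W_1\supset\dots\supset W_{k-1},
\]
in which $W_{j+1}$ is one of the $M$ equal half-open parts of $W_j$. All these intervals have integer endpoints.

Fix a chain. A \emph{sample} is a family $y=(y_{j,i})$ of independent random variables, indexed by $0\le j<k$ and $1\le i\le k$, with $y_{j,i}$ uniform in $W_j$. Then $n_{j,i}=\lceil y_{j,i}\rceil$ is uniform on the integers of $W_j$. Let $d=\lceil3\lambda\rceil$, so that $d\ge2k$, and put
\[
F_y(u)=\sum_{j,i}\Big(\log n_{j,i}+\sum_{l=1}^d\frac{(-1)^{l-1}u^l}{l\,n_{j,i}^l}\Big).
\]
For $0\le u\le1$ we have
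\begin{equation}\label{taylor}
\Big|F_y(u)-\sum_{j,i}\log(n_{j,i}+u)\Big|\le k^2N^{-d}\le T^{-2}.
\end{equation}

The next lemma shows that these polynomials are usually far apart. The use of nested intervals is modelled on the classical proofs of Vinogradov's mean value theorem.

\begin{lemma}\label{lemsep}
There is a set $\cG$ of samples with $\PP(y\notin\cG)\le N^{-k/200}$ such that, for every fixed sample $y'$,
\[
\PP\big(y\in\cG,\ \|F_y-F_{y'}\|_1\le N^{-5k}\big)\le N^{-k^2/25}.
\]
\end{lemma}
\begin{proof}
Fix $y_*\in W_{k-1}$, put $w=N/y_*$, and let $x_{j,i}=M^j(N/y_{j,i}-w)$. Each $x_{j,i}$ lies in $[-1,1]$ and has density at most $4$. Hence $\E|x_{j,i}-b|^{-1/2}\le6$ for every real $b$. Define
\[
V_j=\prod_i|x_{j,i}|^k\prod_{i<i'}|x_{j,i}-x_{j,i'}|.
\]
We integrate $V_j^{-1/(4k)}$ one variable at a time. Each variable occurs in at most $2k$ linear factors, so H\"older's inequality gives $\E V_j^{-1/(4k)}\le6^k$. By \eqref{range},
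\[
\PP(V_j<N^{-k/10})\le6^kN^{-1/40}\le N^{-1/50}.
\]
Let $\cG$ be the event that $V_j\ge N^{-k/10}$ for at least $k/2$ values of $j$. By independence, $\PP(y\notin\cG)\le2^kN^{-k/100}\le N^{-k/200}$.

Suppose that $\|F_y-F_{y'}\|_1\le N^{-5k}$, and let $0\le l\le2k$. By Cauchy's inequality, the sums $\sum_{j,i}(N/n_{j,i})^l$ for $y$ and for $y'$ differ by at most $2kN^{-3k}$. By the binomial theorem, the sums
\begin{equation}\label{powersums}
\sum_{j',i}\big(N/n_{j',i}-w\big)^l
\end{equation}
for $y$ and for $y'$ differ by at most $2k4^kN^{-3k}$.

Now fix $j$, take $k<l\le2k$, and multiply \eqref{powersums} by $M^{jl}\le N^k$. The terms with $j'>j$ contribute at most $k^2M^{-k}\le k^2N^{-1/4}$ in modulus. The terms with $j'=j$ contribute $\sum_ix_{j,i}^l+O(k^2N^{-1/2})$. Consequently the vector
\[
\Psi_j=\Big(\sum_ix_{j,i}^l\Big)_{k<l\le2k}
\]
must lie in a cube of side $N^{-1/5}$, whose position depends only on $y'$ and on the variables $y_{j',i}$ with $j'<j$.

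As a map from $\R^k$ to $\R^k$, $\Psi_j$ has a Jacobian of modulus $V_j\prod_{k<l\le2k}l$. By B\'ezout's theorem, each point has at most $\prod_{k<l\le2k}l$ non-singular preimages. We change variables and condition on the variables with $j'<j$. The probability that $V_j\ge N^{-k/10}$ and that $\Psi_j$ lies in the cube is then at most
\[
4^kN^{k/10}N^{-k/5}\le N^{-k/11}.
\]
If $y\in\cG$, this must happen for at least $k/2$ values of $j$. So the probability in the lemma is at most $2^kN^{-k^2/22}\le N^{-k^2/25}$.
\end{proof}

Put $\Lambda=2k^2\log N$. Then $\|F_y\|_{N/2}\le\Lambda\le N$ for every sample $y$.

\begin{lemma}\label{lemzeros}
If $\|F_y-F_{y'}\|_1>N^{-5k}$, then $F_y-F_{y'}$ has at most $7k$ zeros in $|u|\le2$.
\end{lemma}
\begin{proof}
Choose $u_0$ with $|u_0|\le1$ at which the difference exceeds $N^{-5k}$ in modulus. We apply Jensen's formula to the discs with centre $u_0$ and radii $3$ and $N/3$. It bounds the number of zeros by $\log(2\Lambda N^{5k})/\log(N/9)\le7k$.
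\end{proof}

\subsection{The moment estimate}
Let $T_1=\Lambda T$ and $L=\lfloor T_1^2\rfloor$, so that $L\le T^3$. Take $L$ independent samples $y^{(1)},\dots,y^{(L)}$. We discard $y^{(h)}$ if it is not in $\cG$, or if $\|F_{y^{(h)}}-F_{y^{(h')}}\|_1\le N^{-5k}$ for some $h'\ne h$. Since $N^{-k^2/25}\le T^{-4}$, Lemma \ref{lemsep} shows that each sample is discarded with probability at most $N^{-k/200}+T^{-1}$.

The polynomials $F_y/\Lambda$ of the remaining samples satisfy the hypotheses of Theorem \ref{thmmax}, with $T_1$ in place of $T$ and $J=7k$. Indeed, the bound on the number of zeros is Lemma \ref{lemzeros}. By \eqref{range}, we have $d\le(\log T_1)/2000$ and $\log T_1\ge C_0k^3/121\ge CJ^3$. Finally, the differences have norm at least $N^{-5k-1}$, and this is at least $T_1^{-1/1000}$ when $\lambda_0$ is large.

For an interval $W$, let $f_W(u,t)$ be the mean of $a_n(n+u)^{-it}$ over the integers $n\in W$. For a sample $y$, put $c_y=\prod_{j,i}a_{n_{j,i}}$. By \eqref{taylor}, for $T\le t\le2T$,
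\[
\prod_{j=0}^{k-1}f_{W_j}(u,t)^k=\E\,\frac1L\sum_{h=1}^Lc_{y^{(h)}}\exp\big(-itF_{y^{(h)}}(u)\big)+O(T^{-1}).
\]
We move the supremum over $t$ and the integral over $u$ inside the expectation. We estimate the discarded terms trivially, and the others by Theorem \ref{thmmax}. Since $T\ge N^{k^2/121}$, this gives
\begin{equation}\label{chainbound}
\int_0^1\sup_{T\le t\le2T}\prod_{j=0}^{k-1}|f_{W_j}(u,t)|^k\,du\ll T^{-c/(7k)}+N^{-k/200}+T^{-1}\ll N^{-c_1k},
\end{equation}
with an absolute constant $c_1>0$, uniformly in the chain.

Now choose the chain at random, taking $W_{j+1}$ uniformly among the parts of $W_j$. For fixed $u$ and $t$, the sequence $f_{W_j}$ is a martingale. So $\E(|f_{W_{j+1}}|^p\mid W_j)\ge|f_{W_j}|^p$ for $p\ge1$. Using this for $j=k-2,\dots,0$ in turn, we find that
\[
\E\prod_{j=0}^{k-1}|f_{W_j}|^k\ge|f_{W_0}|^{k^2}.
\]
Averaging \eqref{chainbound} over the chains therefore yields
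\begin{equation}\label{momentbound}
\int_0^1\sup_{T\le t\le2T}\Big|\frac1N\sum_{N<n\le2N}a_n(n+u)^{-it}\Big|^{k^2}du\ll N^{-c_1k}.
\end{equation}

We apply \eqref{momentbound} and Markov's inequality to each of the $N$ truncations of the sequence $(a_n)$. It follows that $S(N,t,u)\le N^{1-c_1/(2k)}$ for all $t\in[T,2T]$, outside a set of $u$ of measure
\[
\ll N^{1-c_1k/2}\le N^{-c_1k/4},
\]
provided that $\lambda_0$ is large. Finally, \eqref{range} implies that $\log N\ge\log^{1/3}T$. Hence $k\log N\ge(\log N\log T)^{1/2}\ge\log^{2/3}T$. Since $k\le11\sqrt\lambda$, Theorem \ref{thmsum} follows.

\section{Proof of Theorem \ref{thmzeta}}
By complex conjugation we may assume that $t>0$.

\subsection{Case $\sigma\le\frac{15}{16}$ or $t\le10^{100}$}
Here no shifts need to be excluded. If $t\le10^{100}$, then Lemma \ref{lemford} gives the bound $O(1)$. If $\sigma\le\frac{15}{16}$, then $(1-\sigma)^{3/2}\le64(1-\sigma)^3$ and $\log^{2/3}t\ll t^{(1-\sigma)^3}$. So the same lemma gives the bound $O(t^{257(1-\sigma)^3})$.

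\subsection{Case $\sigma>\frac{15}{16}$ and $t>10^{100}$}
Let $a_n=1$ and $T_j=2^jT$ for $j\ge0$. We exclude the exceptional sets of Theorem \ref{thmsum} for all pairs $(N,T_j)$ in which $N\ge2$ is a power of $2$ and $N^{\lambda_0}\le T_j$. Their total measure is
\[
\ll\sum_{j\ge0}(\log T_j)\exp(-c\log^{2/3}T_j)\ll\exp\big(-\tfrac c2\log^{2/3}T\big).
\]

Let $u$ lie outside these sets, let $T_j\le t\le2T_j$, and let $N$ be a power of $2$ with $2\le N\le t$. We claim that, for an absolute constant $c_2>0$,
\begin{equation}\label{allN}
S(N,t,u)\ll N\exp\Big(-2c_2\frac{\log^{3/2}N}{\log^{1/2}t}\Big).
\end{equation}
If $N^{\lambda_0}\le T_j$, this is Theorem \ref{thmsum}. Otherwise $1\le\log t/\log N\le2\lambda_0$, and it follows from Lemma \ref{lemvk}.

By Lemma \ref{lemford}, partial summation and \eqref{allN},
\[
|\zeta(s,u)-u^{-s}|\ll\sum_{\nu\ge0}\exp\Big((1-\sigma)y_\nu-\frac{2c_2y_\nu^{3/2}}{\log^{1/2}t}\Big),\qquad y_\nu=\nu\log2.
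\]
The quantity $(1-\sigma)y-c_2y^{3/2}\log^{-1/2}t$ is positive only for $y<c_2^{-2}(1-\sigma)^2\log t$. So it never exceeds $c_2^{-2}(1-\sigma)^3\log t$. Also
\[
\sum_{\nu\ge0}\exp\big(-c_2y_\nu^{3/2}\log^{-1/2}t\big)\ll\log^{1/3}t.
\]
This proves \eqref{main} with $B=\max(257,c_2^{-2})$. The last assertion of Theorem \ref{thmzeta} follows on letting $T\to\infty$.

\section{Some possible improvements on the exponents}
The saving in Theorem \ref{thmsum} has exponent of order $1/J$, where $J$ bounds the number of zeros of a difference of two of our curves. The dependence on $J$ in Theorem \ref{thmtang} is optimal: if $J\ge2K$ and $\cP=\{0,x^J\}$, the proportion considered there has order $\delta^{1/J}$. The value $J\asymp\sqrt\lambda$ comes from Lemma \ref{lemsep}, since we need $N^{k^2}$ to exceed a fixed power of $T$.

What causes a loss is not the number of zeros but their clustering. To go further by this route, one would have to show that $F_y-F_{y'}$ very rarely has many zeros extremely close together. If their number could be bounded independently of $\lambda$, one might hope for the Lindel\"of bound in a fixed half-plane for almost every $u$. We have not proved such an estimate.

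Our method also makes essential use of the integration over $u$. Whether the exponents in \eqref{richert} can be improved uniformly in $u$ remains open.

\end{document}
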